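\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathscr{M}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Tor}{Tor}

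\begin{document}

\title[Residues and normal crossings in arbitrary codimension]
{Logarithmic residues of higher degree and normal crossings in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Theorems of Saito, L\^e--Saito and Granger--Schulze characterize the complex hypersurfaces that are normal crossing in codimension one, both by residues of logarithmic $1$-forms and by local fundamental groups.
We extend both characterizations to every codimension.
A reduced hypersurface is normal crossing in codimension $k$ if and only if the residue of each logarithmic $k$-form is a combination of logarithmic $(k-1)$-forms with weakly holomorphic coefficients.
Equivalently, its local complements have Abelian fundamental groups and no homotopy in degrees $2,\dots,k$.
Nothing is assumed about freeness, the normalization, or the irreducible components.
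\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By a \emph{divisor} we mean a reduced hypersurface $D$ in a complex manifold $S$ of dimension $n$.
Kyoji Saito~\cite{Sai80} associated with $D$ a complex $\Omega^\bullet(\log D)$ of logarithmic differential forms, and with each logarithmic $k$-form a residue.
The residue is a meromorphic $(k-1)$-form on $D$ whose poles reflect the singularities of $D$.
For $k=1$, the residues include all \emph{weakly holomorphic} functions, that is, all holomorphic functions on the normalization $\wt D$.
Saito asked when there are no others.

We call $D$ \emph{normal crossing in codimension $k$} if it is normal crossing away from an analytic subset of codimension at least $k+1$ in $D$.
The \emph{local complement} at a point $p$ is the complement of $D$ in a small ball around $p$.
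In these terms, the answer to Saito's question reads as follows.

\begin{thm}[Saito, L\^e--Saito, Granger--Schulze]\label{old}
The following properties of a divisor $D$ are equivalent:
\begin{enumerate}
\item[(A)] all local complements have Abelian fundamental group;
\item[(B)] $D$ is normal crossing in codimension one;
\item[(C)] all residues of logarithmic $1$-forms are weakly holomorphic.
\end{enumerate}
\end{thm}

Saito~\cite[(2.13)]{Sai80} proved (A) $\Rightarrow$ (B) $\Rightarrow$ (C), and L\^e and Saito~\cite{LS84} proved (B) $\Rightarrow$ (A).
The implication (C) $\Rightarrow$ (B) is the main theorem of Granger and Schulze~\cite{GS14}.
Schulze~\cite{Sch16} extended it from hypersurfaces to reduced equidimensional spaces that are free in codimension one.
These results concern only the singularities of codimension one.
In higher codimension, Libgober~\cite{Lib04} showed that normal crossings force higher homotopy groups of the local complements to vanish (see also \cite{DL03}).
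On the algebraic side, (C) was shown to imply normal crossings everywhere if $D$ is free and $\wt D$ is smooth (see \cite{GS14,Fab15}).

\medskip

The purpose of this article is to show that Theorem~\ref{old} is the case $k=1$ of a statement valid for all $k$: residues of $k$-forms detect exactly the singularities up to codimension $k$.
This requires a substitute for weak holomorphy in higher degree.
Local boundedness is not suitable, as it is neither necessary nor sufficient (see Example~\ref{examples}).
Instead we use the natural inclusion
\[
\Omega^q_D\otimes\M_D\subseteq\Omega^q(\log D)\otimes\M_D,
\]
where $\M_D$ denotes the meromorphic functions on $D$ (see \eqref{inclusion}).

\begin{dfn}\label{weak}
A germ of a meromorphic $q$-form on $D$ is \emph{weakly logarithmic} if it is a linear combination of logarithmic $q$-forms with weakly holomorphic coefficients.
That is, it can be written in $\Omega^q(\log D)\otimes\M_D$ as
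\[
\sum_af_a\xi_a,\qquad f_a\in\O_{\wt D},\quad\xi_a\in\Omega^q(\log D).
\]
\end{dfn}

Since $\Omega^0(\log D)=\O_S$, the weakly logarithmic $0$-forms are the weakly holomorphic functions.
Our main result is the following.

\begin{thm}\label{main}
Let $D$ be a divisor in a complex manifold of dimension $n$, and fix $k$ with $1\le k\le n$.
Then the following conditions are equivalent:
\begin{enumerate}
\item[$(\mathrm A_k)$] every local complement $U$ has Abelian fundamental group and satisfies $\pi_j(U)=0$ for $2\le j\le k$;
\item[$(\mathrm B_k)$] $D$ is normal crossing in codimension $k$;
\item[$(\mathrm C_k)$] the residue of every germ of a logarithmic $k$-form is weakly logarithmic.
\end{enumerate}
\end{thm}

\begin{rmk}
The implication $(\mathrm B_k)\Rightarrow(\mathrm A_k)$ is essentially Libgober's theorem.
The main new content consists of the implications $(\mathrm C_k)\Rightarrow(\mathrm B_k)$ and $(\mathrm A_k)\Rightarrow(\mathrm B_k)$ for $k\ge2$.
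Condition $(\mathrm C_k)$ restricts the residues of forms of the single degree $k$.
In particular, (C) is not assumed, and it is part of the result that $(\mathrm C_k)$ implies $(\mathrm C_j)$ for all $j<k$.
\end{rmk}

The proof also describes the logarithmic forms along such divisors.

\begin{thm}\label{generation}
The conditions of Theorem~\ref{main} are equivalent to
\begin{enumerate}
\item[$(\mathrm D_k)$] locally, $\Omega^k(\log D)$ is generated by wedge products of logarithmic $1$-forms with weakly holomorphic residues.
\end{enumerate}
For $k\ge2$ they imply that the local irreducible components $\{h_i=0\}$ of $D$ are normal, and they are equivalent to
\begin{enumerate}
\item[$(\mathrm E_k)$] at each point, $\Omega^k(\log D)$ is generated by wedge products of the forms $dh_i/h_i$ and of holomorphic $1$-forms.
\end{enumerate}
\end{thm}

\begin{rmk}
Condition $(\mathrm E_1)$ was characterized by Saito~\cite[(2.9)]{Sai80}.
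It is stronger than (B), as the Whitney umbrella shows.
The implication $(\mathrm B_k)\Rightarrow(\mathrm E_k)$ is a relative of the de Rham--Saito lemma~\cite{Sai76}.
For closed forms, related normal forms were obtained by Cerveau and Lins Neto~\cite{CL18}.
\end{rmk}

At the upper end of the range, we obtain characterizations of normal crossing divisors.
One is purely topological, and one involves a single residue.

\begin{cor}\label{nc}
The following properties of a divisor $D$ are equivalent:
\begin{enumerate}
\item\label{nc1} $D$ is normal crossing;
\item\label{nc2} every local complement is homotopy equivalent to a torus;
\item\label{nc3} for every local reduced equation $h$, the residue of $dx_1\wedge\dots\wedge dx_n/h$ is weakly logarithmic;
\item\label{nc4} $D$ is free and satisfies the conditions of Theorem~\ref{old}.
\end{enumerate}
In particular, a divisor satisfying {\rm(A)} is free if and only if all its local complements are $K(\pi,1)$-spaces.
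\end{cor}

The equivalence of \eqref{nc1} and \eqref{nc4}, which arises along the way, is a reformulation of a conjecture of Faber~\cite{Fab15}.

The proof of $(\mathrm C_k)\Rightarrow(\mathrm B_k)$ is organized around the sheaf $\W$ of logarithmic $1$-forms with weakly holomorphic residue.
Condition $(\mathrm C_k)$ says that contractions of logarithmic $k$-forms can be expanded in terms of $\W$ (see Section~\ref{sec-forms}).
The central step is to show that, for a module of projective dimension at most one, this property in the single degree $k$ forces freeness in codimension $k+1$ (see Section~\ref{sec-powers}).
A priori, the bound on the projective dimension of $\W$ holds only in codimension three in $S$.
A connectedness argument then makes it available everywhere (see Section~\ref{sec-algebra}).
The topological part rests on a count of Milnor numbers (see Section~\ref{sec-topology}).

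%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Logarithmic residues and contractions}\label{sec-forms}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we introduce the module $\W$ and use it to reformulate condition $(\mathrm C_k)$.
Unless stated otherwise, we work with germs from now on.

Let $S=(\CC^n,0)$ and $\O=\O_S$, and let $\Theta_S$ be the module of vector fields.
Let $h=h_1\cdots h_m$ be a reduced equation of $D$, with irreducible components $D_i=\{h_i=0\}$.
A meromorphic $q$-form $\omega$ belongs to $\Omega^q(\log D)$ if $h\omega$ and $dh\wedge\omega$ are holomorphic.
This can be tested at the primes $\pp\subset\O$ of height one.
At such a prime, $\Omega^1(\log D)_\pp$ is free and $\Omega^q(\log D)_\pp$ is its $q$th exterior power.
Thus
\begin{equation}\label{hull}
\Omega^q(\log D)=\bigcap_{\height\pp=1}\Lambda^q\,\Omega^1(\log D)_\pp .
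\end{equation}

Let $\O'$ be the localization of $\O$ at the set of elements coprime to $h$, so that $\O'/h\O'=\M_D$.
Put $E^q:=\Omega^q_S\otimes\O'$ and $L^q:=\Omega^q(\log D)\otimes\O'$.
By \cite[(1.1)]{Sai80},
\[
L^q=\frac{dh}h\wedge E^{q-1}+E^q,\qquad hL^q=dh\wedge E^{q-1}+hE^q.
\]
This gives the inclusion used in Definition~\ref{weak}:
\begin{equation}\label{inclusion}
\Omega_D^q\otimes\M_D=E^q/hL^q\subseteq L^q/hL^q=\Omega^q(\log D)\otimes\M_D.
\end{equation}
Write $\omega\in\Omega^k(\log D)$ as $\omega=\frac{dh}h\wedge\xi+\eta$ with $\xi\in E^{k-1}$ and $\eta\in E^k$.
Its \emph{residue} $\rho(\omega)$ is the class of $\xi$ modulo $hL^{k-1}$.
For $\delta\in\Theta_S$, the contraction $\iota_\delta$ satisfies $h\,\iota_\delta\omega=\delta(h)\xi-dh\wedge\iota_\delta\xi+h\,\iota_\delta\eta$.
Therefore
\begin{equation}\label{pairing}
h\,\iota_\delta\omega=\delta(h)\cdot\rho(\omega)\quad\text{in }L^{k-1}/hL^{k-1}.
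\end{equation}
For $k=1$, this is the formula underlying the dual logarithmic residue of \cite[\S3]{GS14}.

\begin{dfn}
We set $\W:=\{\theta\in\Omega^1(\log D)\mid\rho(\theta)\in\O_{\wt D}\}$.
\end{dfn}

This module is the stalk of a coherent sheaf, which was studied by Dolgachev~\cite{Dol07}, mainly for hyperplane arrangements.
Every weakly holomorphic function is a residue (see \cite[(2.8)]{Sai80}), so there is an exact sequence
\begin{equation}\label{sequence}
0\longrightarrow\Omega^1_S\longrightarrow\W\overset{\rho}\longrightarrow\O_{\wt D}\longrightarrow0.
\end{equation}
The residue of $dh_i/h_i$ is the $i$th idempotent of $\O_{\wt D}=\prod_i\O_{\wt D_i}$.

\begin{lem}\label{pd}
Let $\pp\subset\O$ be a prime ideal.
\begin{enumerate}
\item\label{pd1} If $\height\pp=1$, then $\W_\pp=\Omega^1(\log D)_\pp$.
\item\label{pd2} If $\height\pp\le3$, then $\pd_{\O_\pp}\W_\pp\le1$.
\item\label{pd3} If all $D_i$ are normal, then $\pd_\O\W\le1$ and $\W=\Omega^1_S+\sum_i\O\frac{dh_i}{h_i}$.
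\end{enumerate}
\end{lem}

\begin{proof}
Part \eqref{pd1} holds because $D$ is generically smooth.
For \eqref{pd2} we may assume $h\in\pp$.
Normal rings of dimension at most two are Cohen--Macaulay, so $(\O_{\wt D})_\pp$ is a Cohen--Macaulay $\O_\pp$-module of codimension one.
By the Auslander--Buchsbaum formula it has projective dimension one, and \eqref{sequence} gives the claim.
In \eqref{pd3} we have $\O_{\wt D}=\prod_i\O/h_i\O$, and both assertions follow from \eqref{sequence}.
\end{proof}

\begin{prp}\label{contraction}
The residue of $\omega\in\Omega^k(\log D)$ is weakly logarithmic if and only if there are finitely many $\theta_a\in\W$ and $\eta_a\in\Omega^{k-1}(\log D)$ such that
\begin{equation}\label{expand}
\iota_\delta\omega=\sum_a\theta_a(\delta)\,\eta_a\quad\text{for all }\delta\in\Theta_S.
\end{equation}
\end{prp}

\begin{proof}
Assume \eqref{expand}.
Since $h$ is reduced, there is a $\delta$ such that $\delta(h)$ is invertible in $\M_D$.
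Multiplying \eqref{expand} by $h$ and applying \eqref{pairing} to $\omega$ and to the $\theta_a$, we obtain $\rho(\omega)=\sum_a\rho(\theta_a)\eta_a$.

Conversely, let $\rho(\omega)=\sum_af_a\xi_a$ as in Definition~\ref{weak}.
By \eqref{sequence}, there are $\theta_a\in\W$ with $\rho(\theta_a)=f_a$.
Set
\[
\zeta_j:=\iota_{\p_j}\omega-\sum_a\theta_a(\p_j)\,\xi_a,\qquad j=1,\dots,n.
\]
By \eqref{pairing}, $h\zeta_j\in hL^{k-1}$ and hence $\zeta_j\in L^{k-1}$.
As $\zeta_j$ has no poles off $D$, it follows that $\zeta_j\in\Omega^{k-1}(\log D)$.
Now
\[
\iota_\delta\omega=\sum_jdx_j(\delta)\,\zeta_j+\sum_a\theta_a(\delta)\,\xi_a
\]
is an expansion of the form \eqref{expand}.
\end{proof}

\begin{exa}\label{examples}\
\begin{enumerate}
\item Let $h=xy$, and let $e_1,e_2\in\O_{\wt D}$ be the idempotents of $\{x=0\}$ and $\{y=0\}$.
Then
\[
\rho\Bigl(\frac{dx}x\wedge\frac{dy}y\Bigr)=e_1\frac{dy}y-e_2\frac{dx}x
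\]
is weakly logarithmic, but not bounded.
\item Let $k\ge2$ and $h=x_0^2+\dots+x_k^2$ on $\CC^{k+1}$.
Every logarithmic $k$-form is equal to $\iota_\delta(dx_0\wedge\dots\wedge dx_k)/h$ for a vector field $\delta$ tangent to $D$, and such a field vanishes at $0$.
On $D\setminus\{0\}$ the residue has length proportional to $|\delta|/|dh|$, so it is bounded near $0$.
Nevertheless $(\mathrm B_k)$ fails.
\end{enumerate}
\end{exa}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Exterior powers and freeness}\label{sec-powers}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we turn the existence of expansions \eqref{expand} into a freeness criterion.

Let $(R,\mm)$ be a regular local ring containing $\QQ$, with quotient field $K$.
We indicate $-\otimes_RK$ by a subscript $K$.
For a finite torsion free $R$-module $M$, let $M^{(q)}$ be the image of $\Lambda^qM$ in $\Lambda^qM_K$.
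Its reflexive hull is
\[
M^{[q]}:=\bigcap_{\height\pp\le1}\Lambda^qM_\pp\subseteq\Lambda^qM_K.
\]

\begin{prp}\label{criterion}
Let $M$ be a finite torsion free $R$-module of rank $n$ with $\pd M\le1$, and let $1\le k\le n$.
Then the following are equivalent:
\begin{enumerate}
\item\label{cr1} $M_\pp$ is free for all primes $\pp$ of height at most $k+1$;
\item\label{cr2} $M^{[k]}=M^{(k)}$;
\item\label{cr3} for each $\omega\in M^{[k]}$ there are finitely many $\theta_a\in M$ and $\eta_a\in M^{[k-1]}$ such that $\iota_v\omega=\sum_av(\theta_a)\eta_a$ for all $v\in\Hom_K(M_K,K)$.
\end{enumerate}
\end{prp}

We prepare the proof with two lemmas.
Let $G$ be a finite free $R$-module with dual $G^*$, and let $\varphi_1,\dots,\varphi_r\in\mm G$ with $r\ge1$.
Put
\[
\Phi:=\varphi_1\wedge\dots\wedge\varphi_r,\qquad
Z^q:=\{z\in\Lambda^{r+q}G\mid\varphi_j\wedge z=0\text{ for all }j\}.
\]
Clearly $\Phi\wedge\Lambda^qG\subseteq Z^q$.
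The first lemma is an instance of the rigidity and depth sensitivity of generalized Koszul complexes, which go back to Buchsbaum and Rim~\cite{BR64} (see also \cite{Leb74}).

\begin{lem}\label{depth}
Let $G$ have rank $n+r$, and let $c$ be the height of the ideal $I_r(\varphi)$ generated by the coefficients of $\Phi$.
For $1\le k\le n$, we have $Z^k=\Phi\wedge\Lambda^kG$ if and only if $c\ge k+2$.
\end{lem}

\begin{proof}
Regard $\varphi$ as a map $G^*\to R^r$, and let $C(\varphi)$ be the associated complex $\mathscr C^{n-k}$ of \cite[A2.6]{Eis95}.
It has length $n+1$.
Under the identifications $\Lambda^jG^*\cong\Lambda^{n+r-j}G$, its part around homological degree $n-k$ is, up to signs,
\[
\Lambda^kG\xrightarrow{\ \Phi\wedge\ }\Lambda^{r+k}G\xrightarrow{\ (\varphi_j\wedge)_j\ }(\Lambda^{r+k+1}G)^{\oplus r}.
\]
Thus $H_{n-k}(C(\varphi))=Z^k/(\Phi\wedge\Lambda^kG)$.

Let $X$ be a generic matrix of the same size as $\varphi$, and put $P:=R[X]_{(\mm,X)}$.
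The ideal $I_r(X)$ has grade $n+1$.
By \cite[Thm.~A2.10]{Eis95}, $C(X)$ is therefore a free resolution of a module $N$, namely of $P/I_r(X)$ if $k=n$, and of the $(n-k)$th symmetric power of the cokernel of $X$ otherwise.
The support of $N$ is $V(I_r(X))$, so $N$ is Cohen--Macaulay of codimension $n+1$.

The $s=r(n+r)$ entries of $X-\varphi$ form a regular sequence $y$ in the maximal ideal of $P$, and $P/(y)=R$.
Hence
\[
H_j(C(\varphi))=\Tor_j^P(N,R)=H_j(y;N)
\]
is Koszul homology.
Over a local ring, it is non-zero exactly for $0\le j\le s-\grade(y,N)$ (see \cite[Thms.~17.4, 17.6]{Eis95}).
Here
\[
\grade(y,N)=\dim N-\dim N/(y)N=(\dim R+s-n-1)-(\dim R-c).
\]
So $H_{n-k}(C(\varphi))=0$ if and only if $n-k>n+1-c$.
\end{proof}

The second lemma is what allows us to work in a single degree.
It derives divisibility by the product $\Phi$ from divisibility by the individual factors.

\begin{lem}\label{division}
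Let $k\ge0$.
Suppose that for every $z\in Z^k$ there are $w_1,\dots,w_r\in\Lambda^{r+k-1}G$ such that
\begin{equation}\label{divide}
\varphi_j\wedge w_i=\delta_{ij}\,z\quad\text{for all }i,j.
\end{equation}
Then $Z^k=\Phi\wedge\Lambda^kG$.
\end{lem}

\begin{proof}
We use induction on $k$, for all $G$ and $\varphi$ at once.

Let $k=0$.
We may assume that $Z^0\ne0$.
As $R$ is factorial, there is a $z\in Z^0$ with coprime coefficients.
It remains non-zero over the residue field of any prime of height at most one.
By \eqref{divide}, the $\varphi_j$ are linearly independent over each of these fields.
Hence $\Phi$ is non-zero with coprime coefficients, and $Z^0_K=K\Phi$.
It follows that $Z^0=R\Phi$.

Let $k\ge1$, and let $z$ and the $w_i$ be as in \eqref{divide}.
Choose a basis $(g_l)$ of $G$ with dual basis $(v_l)$, and set
\[
y_l:=\iota_{v_l}z-\sum_iv_l(\varphi_i)\,w_i.
\]
Contracting the relation $\varphi_j\wedge z=0$ gives $\varphi_j\wedge\iota_{v_l}z=v_l(\varphi_j)z$.
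Therefore $y_l\in Z^{k-1}$.
Moreover,
\[
\sum_lg_l\wedge y_l=(r+k)z-\sum_i\varphi_i\wedge w_i=kz.
\]
Since $k$ is invertible in $R$, it suffices to show that
\begin{equation}\label{step}
g\wedge Z^{k-1}\subseteq\Phi\wedge\Lambda^kG
\end{equation}
for each basis element $g$.

Write $G=Rg\oplus G'$ and $\varphi_j=a_jg+\varphi_j'$, with $a_j\in\mm$ and $\varphi'_j\in\mm G'$.
Let $\Phi'$ and $Z'\subseteq\Lambda^{r+k-1}G'$ be the analogues of $\Phi$ and $Z^{k-1}$ for $G'$ and $\varphi'$.
We claim that $Z'$ satisfies the hypothesis of the lemma.
This means that $(Z')^{\oplus r}$ is contained in
\[
B:=\{(\varphi'_j\wedge w)_j\mid w\in\Lambda^{r+k-2}G'\}\subseteq(\Lambda^{r+k-1}G')^{\oplus r}.
\]
Fix $z'\in Z'$ and an index $i$.
Then $g\wedge z'\in Z^k$.
Write the corresponding element $w_i$ of \eqref{divide} as $u-g\wedge w$, with $u\in\Lambda^{r+k-1}G'$ and $w\in\Lambda^{r+k-2}G'$.
For all $j$, we obtain
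\[
\delta_{ij}\,g\wedge z'=\varphi_j'\wedge u+g\wedge(a_ju+\varphi'_j\wedge w).
\]
Comparing components shows that $u\in Z'$ and $\delta_{ij}z'=a_ju+\varphi'_j\wedge w$.
As $i$ and $z'$ are arbitrary, this yields
\[
(Z')^{\oplus r}\subseteq\mm\,(Z')^{\oplus r}+B.
\]
Nakayama's lemma, applied to $((Z')^{\oplus r}+B)/B$, proves the claim.
By induction, $Z'=\Phi'\wedge\Lambda^{k-1}G'$.

The component in $\Lambda^{r+k-1}G'$ of any element of $Z^{k-1}$ lies in $Z'$.
Hence $g\wedge Z^{k-1}\subseteq g\wedge Z'$.
Since $g\wedge\Phi'=g\wedge\Phi$, the inclusion \eqref{step} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}]
The Leibniz rule for contractions shows that \eqref{cr2} implies \eqref{cr3}.
If $M$ is free, then all three conditions hold.
Otherwise choose a minimal free resolution
\[
0\longrightarrow R^r\xrightarrow{\ (\varphi_1,\dots,\varphi_r)\ }G\longrightarrow M\longrightarrow0,
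\]
so that $r\ge1$ and $\varphi_j\in\mm G$.
At a prime $\pp$ of height at most one, $M_\pp$ is free, and the $\varphi_j$ are part of a basis of $G_\pp$.
Multiplication by $\Phi$ therefore embeds $\Lambda^qM_K$ into $\Lambda^{r+q}G_K$.
It identifies $M^{[q]}$ with $Z^q$ and $M^{(q)}$ with $\Phi\wedge\Lambda^qG$.
The non-free locus of $M$ is $V(I_r(\varphi))$, so \eqref{cr1} and \eqref{cr2} are equivalent by Lemma~\ref{depth}.

Assume \eqref{cr3}, and let $z=\Phi\wedge\omega\in Z^k$.
Express the $\theta_a$ in terms of a basis $(g_l)$ of $G$.
This gives elements $y_l\in Z^{k-1}$ such that the linear map
\[
A\colon G^*\to\Lambda^{r+k-1}G,\qquad A(v):=\iota_vz-\sum_lv(g_l)\,y_l,
\]
after extension to $K$, vanishes on all $v$ with $v(\varphi_1)=\dots=v(\varphi_r)=0$.
Thus $A(v)=\sum_iv(\varphi_i)w_i$ with $w_i\in\Lambda^{r+k-1}G_K$.
For each $i$ and each prime $\pp$ of height one, there is a $v\in G_\pp^*$ with $v(\varphi_j)=\delta_{ij}$.
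Then
\[
w_i=A(v)\in\Lambda^{r+k-1}G_\pp,\qquad\varphi_j\wedge w_i=\varphi_j\wedge\iota_vz=\delta_{ij}z.
\]
As $R$ is normal, the $w_i$ lie in $\Lambda^{r+k-1}G$.
They satisfy \eqref{divide}, and Lemma~\ref{division} gives \eqref{cr2}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Normal crossings in higher codimension}\label{sec-algebra}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we prove the algebraic part of our results.
We first identify the non-free locus of $\W$.

Let $\ord$ be the order of vanishing at the origin, extended to a valuation on meromorphic functions.
For a meromorphic $q$-form $\omega=\sum_Ia_I\,dx_I$, put
\[
\nu(\omega):=q+\min_I\ord a_I.
\]
This number is invariant under linear changes of coordinates.
We have $\nu(\omega\wedge\omega')\ge\nu(\omega)+\nu(\omega')$ and $\nu(dh_i/h_i)\ge0$.
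Let $e:=\ord h$ be the multiplicity of $D$.

\begin{lem}\label{order}
If the residue of $\theta\in\W$ vanishes at all points of $\wt D$ above the origin, then $\nu(\theta)\ge1$.
\end{lem}

\begin{proof}
Choose linear coordinates such that $h$ has order $e$ on every coordinate axis, and write $\theta=\sum_ja_j\,dx_j$.
By symmetry, it suffices to show that $\ord a_n\ge0$.

Write $x=(x',x_n)$.
Up to a unit, $h$ is a Weierstrass polynomial $P$ in $x_n$ of degree $e$.
Since $\ord P=e$, its roots $t_1,\dots,t_e$ over $x'$ are $O(|x'|)$.
Weierstrass division gives $a_n=b+Q/P$, where $b\in\O$ and $Q\in\CC\{x'\}[x_n]$ has degree less than $e$.
For $x'$ off the discriminant of $P$, the line $\{x'\}\times\CC$ is transversal to $D$.
The residue of $a_n\,dx_n$ at $t_j$ is then the value of $f:=\rho(\theta)$ at $(x',t_j)$.
Partial fraction decomposition yields
\[
Q(x)=\sum_{j=1}^ef(x',t_j)\prod_{l\ne j}(x_n-t_l).
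\]
By hypothesis, $f$ tends to zero at the origin.
So $Q(x)=o(|x|^{e-1})$ on a dense set, and by continuity everywhere.
Hence $\ord Q\ge e$ and $\ord a_n\ge0$.
\end{proof}

\begin{prp}\label{free}
The module $\W$ is free if and only if $D$ is normal crossing.
\end{prp}

\begin{proof}
If $h=x_1\cdots x_m$, then the usual basis of $\Omega^1(\log D)$ lies in $\W$.

Conversely, let $\theta_1,\dots,\theta_n$ be a basis of $\W$.
By Lemma~\ref{pd}.\eqref{pd1}, $\theta_1\wedge\dots\wedge\theta_n$ is a unit multiple of $dx_1\wedge\dots\wedge dx_n/h$, so that
\[
\nu(\theta_1\wedge\dots\wedge\theta_n)=n-e.
\]
Write $\theta_j=\alpha_j+\beta_j$, where $\alpha_j$ is a $\CC$-linear combination of the $dh_i/h_i$ and $\rho(\beta_j)$ vanishes above the origin.
By Lemma~\ref{order}, $\nu(\beta_j)\ge1$.
Expanding the product, we find a non-zero wedge product $\alpha$ of $s$ of the $\alpha_j$, for some $s\ge0$, such that
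\[
n-e\ge\nu(\alpha)+n-s.
\]
Since $\alpha\ne0$, we have $s\le m$.
On the other hand, $\nu(\alpha)\ge0$ and $m\le e$.
This forces $s=m=e$ and $\nu(\alpha)=0$.
Hence $\alpha$ is a constant multiple of $dh_1\wedge\dots\wedge dh_m/h$, and $\nu(\alpha)=0$ says that $dh_1\wedge\dots\wedge dh_m$ does not vanish at the origin.
So the $h_i$ are part of a coordinate system.
\end{proof}

Let $T$ be the set of points at which $D$ is not normal crossing.
By Proposition~\ref{free}, applied at all nearby points, $T$ is the non-free locus of a coherent sheaf with stalk $\W$.
In particular, $T$ is analytic and, for the germ $D$,
\begin{equation}\label{Bk}
(\mathrm B_k)\iff\W_\pp\text{ is free for all primes }\pp\subset\O\text{ with }\height\pp\le k+1.
\end{equation}

The proof of the next lemma is a local version of an argument of Fulton and Hansen~\cite{FH79}.

\begin{lem}\label{normal}
If $D$ is normal crossing in codimension two, then all $D_i$ are normal.
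\end{lem}

\begin{proof}
We may assume that $T\ne\emptyset$, so that $0\le\dim T\le n-4$.
We use Grothendieck's connectedness theorem \cite[Exp.~XIII, Thm.~2.1]{Gro68}, which applies to analytic germs by completion.
It states that if the zero set of $s$ functions on an irreducible germ of dimension $d$ is the union of two proper closed analytic subsets, then these meet in dimension at least $d-s-1$.

The germ $\wt D_i\times\wt D_i$ is irreducible of dimension $2n-2$.
The subset $Y=\wt D_i\times_S\wt D_i$ is defined by $n$ equations, and the diagonal $\Delta$ is an irreducible component of $Y$.
Suppose that there are other components, and let $Y'$ be their union.
Then $\dim(\Delta\cap Y')\ge n-3$.
But over $D_i\setminus T$ the map $\wt D_i\to S$ is an immersion, and hence locally injective.
So $\Delta\cap Y'$ lies over $T$, contradicting $\dim T\le n-4$.

Therefore $\wt D_i\to D_i$ is injective, and $D_i$ is smooth outside $T$.
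Being a hypersurface, $D_i$ is normal by Serre's criterion.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{generation}, except for $(\mathrm A_k)$]
It suffices to argue for germs.
By \eqref{hull} and Lemma~\ref{pd}.\eqref{pd1}, we have $\W^{[q]}=\Omega^q(\log D)$, and the same holds after localization at any prime.
Thus $(\mathrm D_k)$ is condition \eqref{cr2} of Proposition~\ref{criterion} for $M=\W$.
By Proposition~\ref{contraction}, $(\mathrm C_k)$ is condition \eqref{cr3}.
The implication $(\mathrm E_k)\Rightarrow(\mathrm D_k)$ is clear, and $(\mathrm D_k)\Rightarrow(\mathrm C_k)$ follows from the Leibniz rule.

Assume $(\mathrm C_k)$.
Condition \eqref{cr3} is linear in $\omega$, so it passes to all localizations $\W_\pp$.
By Lemma~\ref{pd}.\eqref{pd2} and Proposition~\ref{criterion}, $\W_\pp$ is free whenever $\height\pp\le\min\{k+1,3\}$.
For $k=1$, this is $(\mathrm B_1)$ by \eqref{Bk}.
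For $k\ge2$, it is $(\mathrm B_2)$.
In that case the $D_i$ are normal by Lemma~\ref{normal}, and $\pd_\O\W\le1$ by Lemma~\ref{pd}.\eqref{pd3}.
Now Proposition~\ref{criterion} applies to $\W$ itself, and \eqref{Bk} gives $(\mathrm B_k)$.

Finally, assume $(\mathrm B_k)$.
For $k=1$, Saito's implication (B) $\Rightarrow$ (C) gives $(\mathrm D_1)$.
For $k\ge2$, the $D_i$ are normal by Lemma~\ref{normal}.
By Lemma~\ref{pd}.\eqref{pd3}, \eqref{Bk} and Proposition~\ref{criterion}, we have $\Omega^k(\log D)=\W^{(k)}$.
The description of $\W$ in Lemma~\ref{pd}.\eqref{pd3} turns this into $(\mathrm E_k)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Aspherical local complements}\label{sec-topology}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we prove that $(\mathrm A_k)$ and $(\mathrm B_k)$ are equivalent.
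Then we deduce Corollary~\ref{nc}.

Let $B_\epsilon$ be a small open ball around the origin, and put $U:=B_\epsilon\setminus D$.
The map $(h_1,\dots,h_m)\colon U\to(\CC^*)^m$ induces an isomorphism $H_1(U,\ZZ)\cong\ZZ^m$.
For $f\in\{h,h_1,\dots,h_m\}$, let $F_f:=B_\epsilon\cap\{f=t\}$, $0<|t|\ll\epsilon$, be the Milnor fiber.
We use the Milnor--L\^e fibration theorem \cite{Mil68,Le77}, for a stratification adapted to $D$.
For $0<\tau\ll\epsilon$, the function $f$ fibers $U\cap\{|f|<\tau\}$ over a punctured disc, and the inclusion of this set in $U$ is a homotopy equivalence.
Consequently, $F_f\setminus D$ is homotopy equivalent to the infinite cyclic cover of $U$ defined by the surjection $f_*\colon\pi_1(U)\to\pi_1(\CC^*)$.

\begin{prp}\label{isolated}
Let $n\ge2$, and let $D$ be normal crossing outside the origin.
If $\pi_1(U)$ is Abelian and $\pi_j(U)=0$ for $2\le j\le n-1$, then $D$ is normal crossing.
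\end{prp}

\begin{proof}
We have $\pi_1(U)=\ZZ^m$.
The Milnor fiber $F_h$ has the homotopy type of a complex of dimension at most $n-1$.
Its universal cover is $(n-1)$-connected by hypothesis, and hence contractible.
So $U$ is aspherical, and each $F_f\setminus D$ is homotopy equivalent to the torus $(S^1)^{m-1}$.
Taking $f=h$ shows that $m\le n$.

Fix $i$.
For $J\subseteq\{1,\dots,m\}\setminus\{i\}$, put $X_J:=\bigcap_{j\in J}D_j$, with $X_\emptyset=S$.
Define integers $\mu_{i,J}$ by
\[
\chi(F_{h_i}\cap X_J)=1+(-1)^{n-1-|J|}\mu_{i,J}.
\]
The Euler characteristic is additive over complex analytic strata, so
\[
\chi(F_{h_i}\setminus D)=\sum_J(-1)^{|J|}\chi(F_{h_i}\cap X_J)=\sum_J(-1)^{|J|}+(-1)^{n-1}\sum_J\mu_{i,J}.
\]
The left-hand side is $\chi((S^1)^{m-1})=\sum_J(-1)^{|J|}$.
Therefore
\begin{equation}\label{sum}
\sum_J\mu_{i,J}=0.
\end{equation}

We claim that each $D_i$ is smooth outside the origin.
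This is clear for $n=2$.
For $n\ge4$, it follows from Lemma~\ref{normal}.
For $n=3$, we check that all terms of \eqref{sum} are non-negative.
\begin{itemize}
\item Let $J=\emptyset$.
By \cite{LS84}, the local complement of the irreducible germ $D_i$ has fundamental group $\ZZ$.
So $F_{h_i}$ is simply connected and $\mu_{i,\emptyset}=b_2(F_{h_i})$.
\item Let $J=\{j\}$.
The curve $D_i\cap D_j$ is a generically reduced complete intersection, and hence reduced.
Nearby fibers in a flat deformation of a reduced curve germ are connected (see \cite[Thm.~4.2.2]{BG80}).
This applies to $h_i\colon D_j\to\CC$, so $\mu_{i,J}=b_1(F_{h_i}\cap D_j)$.
\item Let $|J|=2$.
Then $X_J$ is a curve which meets $D_i$ only at the origin.
So $F_{h_i}\cap X_J$ is a non-empty finite set and $\mu_{i,J}\ge0$.
\end{itemize}
It follows that $\mu_{i,\emptyset}=0$, and $F_{h_i}$ has the rational homology of a point.
The Lefschetz number of the monodromy of $h_i$ is thus equal to $1$.
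By A'Campo's theorem~\cite{AC73}, this number is $0$ at any critical point.
Hence $D_i$ is smooth, and the claim is proved.

By the claim and since $m\le n$, the equations $h_j$, $j\in J\cup\{i\}$, define a complete intersection with at most an isolated singularity.
Its Milnor fiber is $F_{h_i}\cap X_J$, which is a bouquet of spheres of dimension $n-1-|J|$ by Hamm's theorem~\cite{Ham71}.
The number of spheres is $\mu_{i,J}$, so $\mu_{i,J}\ge0$.
By \eqref{sum}, all $\mu_{i,J}$ vanish.

Suppose now that $dh_1,\dots,dh_{i-1}$ are linearly independent at the origin, and let $J=\{1,\dots,i-1\}$.
Then $X_J$ is smooth, and $\mu_{i,J}=0$ is the Milnor number of the function $h_i|_{X_J}$, which has at most an isolated critical point.
So this function is a submersion, and $dh_1,\dots,dh_i$ are linearly independent at the origin.
By induction on $i$, the divisor $D$ is normal crossing.
\end{proof}

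\begin{proof}[End of the proof of Theorem~\ref{main}]
We return to a divisor $D$ in a manifold $S$.

Assume $(\mathrm B_k)$.
The local fundamental groups are Abelian by \cite{LS84}, which settles the case $k=1$.
Let $k\ge2$.
Outside $T$, the local complements are homotopy equivalent to tori.
At $p\in T$, Lemma~\ref{normal} shows that the irreducible components of $(D,p)$ are smooth and cross normally outside $T$.
In this situation, Libgober~\cite[Thm.~2.2, Cor.~2.3]{Lib04} proved that the local complement $U$ satisfies $\pi_j(U)=0$ for $2\le j<n-1-\dim_pT$.
Since $\dim_pT\le n-k-2$, condition $(\mathrm A_k)$ follows.

Conversely, assume $(\mathrm A_k)$, and suppose that $T$ has an irreducible component of codimension $c\le k+1$ in $S$.
Note that $c\ge2$.
Choose a complex analytic Whitney stratification of $S$ such that $T$ and the loci where $D$ has a given multiplicity are unions of strata.
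Let $p$ be a general point of that component, so that $T$ coincides with a stratum near $p$.
Let $(N,p)$ be a submanifold of dimension $c$ transversal to this stratum.
Near $p$, it is transversal to all strata and meets $T$ only in $p$.
At any other point of $D\cap N$, it is therefore transversal to the intersection of the local branches of $D$.
Hence a reduced equation $h=h_1\cdots h_m$ of $(D,p)$ restricts to a reduced equation of $D\cap N$, and $D\cap N$ is normal crossing outside $p$.

Whitney stratifications are topologically locally trivial (see \cite[Part~I, Ch.~1]{GM88}).
So the local complements of $D$ and of $D\cap N$ at $p$ are homotopy equivalent.
Since $c-1\le k$, Proposition~\ref{isolated} shows that $D\cap N$ is normal crossing at $p$.
Comparing first Betti numbers of the local complements, we see that $D\cap N$ has exactly $m$ irreducible components.
These must be defined by the $h_i|_N$.
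Hence the $dh_i$ are linearly independent at $p$, contradicting $p\in T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nc}]
Condition \eqref{nc1} is $(\mathrm B_n)$.
It implies \eqref{nc2}, which in turn implies $(\mathrm A_n)$.
Condition \eqref{nc3} is $(\mathrm C_n)$, because $dx_1\wedge\dots\wedge dx_n/h$ generates $\Omega^n(\log D)$.
So the first three conditions are equivalent by Theorem~\ref{main}, and they clearly imply \eqref{nc4}.
Under \eqref{nc4}, the sheaf $\W=\Omega^1(\log D)$ is locally free, and \eqref{nc1} follows from Proposition~\ref{free}.
Finally, a local complement with Abelian fundamental group is aspherical exactly if it is homotopy equivalent to a torus.
The last assertion is thus the equivalence of \eqref{nc2} and \eqref{nc4}.
\end{proof}

\begin{rmk}
The proof in Section~\ref{sec-algebra} shows that $(\mathrm C_k)$ at a single point implies $(\mathrm B_k)$ near that point.
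By contrast, $(\mathrm A_k)$ has to be imposed at the nearby points as well.
For the homogeneous equation $h=z(yz-x^2)$, the map $(x,z,yz-x^2)$ identifies $\CC^3\setminus D$ with $\CC\times(\CC^*)^2$.
So the local complement at the origin is homotopy equivalent to a torus, although $D$ is not even normal crossing in codimension one.
\end{rmk}

\end{document}
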